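\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\pd}{\partial}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hamilton's Type I models need not be solitons]
{A Type I singularity of Ricci flow whose Hamilton models are not solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Antecedents}

Let $(M^n,g(t))$ be a Ricci flow on a closed manifold that becomes singular at
time $0$. The singularity is of \emph{Type I} if
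\[
\Omega=\limsup_{t\nearrow0}\,|t|\max_M|\Rm(\cdot,t)|<\infty .
\]
R.~Hamilton \cite[\S16]{H1} attached models to such a singularity by magnifying
the solution where its curvature is largest. One chooses points $(p_i,t_i)$ with
$t_i\nearrow0$ such that $Q_i=|\Rm(p_i,t_i)|$ satisfies $|t_i|Q_i\to\Omega$. By
Hamilton's compactness theorem \cite{H2} and Perelman's noncollapsing theorem
\cite{P}, the pointed flows $(M,Q_i\,g(t_i+t/Q_i),p_i)$ subconverge to a complete
ancient solution. We call any such limit a \emph{Hamilton model}.

The expectation that Type I singularities are modeled on shrinking solitons is
usually attributed to Hamilton, and much is known in its favor. N.~Sesum
\cite{Se} confirmed it for compact limits. Building on work of A.~Naber
\cite{Na}, Enders, M\"uller, and Topping \cite{EMT} proved that blow-ups about a
\emph{fixed} singular point converge to nontrivial gradient shrinking solitons;
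see also \cite{MM}. In dimension three, every Hamilton model is a shrinking
soliton, because the same is true of every Type I $\kappa$-solution \cite{Ni,Zh}.

The points $p_i$ in Hamilton's construction move, however, and the results for
fixed base points do not apply to them. Some care in choosing moving points is
certainly needed. Carson, Isenberg, Knopf, and \v{S}e\v{s}um \cite{CIKS} found
noncompact flows, singular at spatial infinity, with Type I blow-up limits that are
not solitons. On a closed manifold, one can multiply the neckpinch of \cite{AK} by
a round sphere that vanishes at the same time. Base points on the flanks of the
neck then give products of spheres with different extinction times. But in that
example the curvature is largest at the neck itself, and the Hamilton models are
solitons. To our knowledge, the following question has remained open:
\emph{is every Hamilton model of a Type I singularity on a closed manifold a Ricci
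soliton?}

We show that the answer is no in every dimension $n\geq7$. In our example, none
of the Hamilton models is a soliton. We do not settle dimensions $4$, $5$, and $6$.

\subsection{Overview}

The example is a neckpinch whose cross section is $\CP^3$. This space carries a
two-parameter family of $\mathrm{Sp}(2)$-invariant metrics. Up to scale, two of
them are Einstein: the Fubini--Study metric and the nearly K\"ahler metric
$h_{\mathrm{NK}}$ of W.~Ziller \cite{Zi}. We summarize the behavior of the example
as follows.

\begin{theorem}\label{thm:main}
There is a Ricci flow $g(t)$, $t_0\leq t<0$, on $S^1\times\CP^3$ that develops a
Type I singularity at $t=0$, exactly on the fiber $\Sigma=\{0\}\times\CP^3$. Let
$d$ denote the distance to $\Sigma$ at time $t$. There is a continuous function
$G$ on $[0,1]$ such that
\begin{equation}\label{eq:profile}
|t|\,|\Rm|=G\Bigl(\frac{d^{10}}{d^{10}+|t|}\Bigr)+o(1)
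\qquad\text{uniformly as }t\nearrow0,
\end{equation}
and
\[
\max G>G(0)=3/\sqrt5,\qquad G(1)=0 .
\]
Suppose that $t_i\nearrow0$ and $d(p_i,t_i)^{10}/|t_i|\to D\in[0,\infty]$. The
flows $|t_i|^{-1}g(|t_i|t)$, based at $p_i$, behave as follows.

\textbf{Inner region:} if $D=0$, they converge to the shrinking soliton
$\R\times(\CP^3,h_{\mathrm{NK}})$.

\textbf{Intermediate region:} if $0<D<\infty$, they converge to the product of
$\R$ with a homogeneous, non-Einstein ancient solution on $\CP^3$. No time slice
of this limit is a Ricci soliton.

\textbf{Outer region:} if $D=\infty$, then $|t_i|\,|\Rm(p_i,t_i)|\to0$.
\end{theorem}

Thus the curvature is largest at distance of order $|t|^{1/10}$ from the singular
set, far beyond the parabolic scale $|t|^{1/2}$. Moreover, $\Omega=\max G$ is
strictly larger than the corresponding constant $G(0)$ of the tangent flow.

\begin{corollary}\label{cor:main}
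For every $n\geq7$, there are a Type I Ricci flow on a closed $n$-manifold and a
constant $c<1$ with the following property. If $t_i\nearrow0$ and
$|\Rm(p_i,t_i)|\geq c\max_M|\Rm(\cdot,t_i)|$, then no blow-up limit along
$(p_i,t_i)$ at the scale of the curvature is a Ricci soliton. In particular, no
Hamilton model of this flow is a Ricci soliton.
\end{corollary}

The proof has three parts.

\medskip
\noindent\textbf{The cross section.} In Section~\ref{sec:fiber}, we find
coordinates $(s,p)$ on the invariant metrics near the ray through
$h_{\mathrm{NK}}$ in which Ricci flow reads $\dot s=-1$, $\dot p=0$. The shape of
the metric is determined by $z=ps^{-2/5}$. Its curvature is $|\Rm|=F(z)/s$, where
$F'(0)<0$.

\medskip
\noindent\textbf{The neck.} In Section~\ref{sec:neck}, we construct a flow whose
fiber at position $x$ has $s\approx x^{10}+|t|$ and $p\approx-\delta x^4$. If
$\zeta=x^{10}/(x^{10}+|t|)$, this makes
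\[
|t|\,|\Rm|\approx(1-\zeta)F(-\delta\zeta^{2/5}).
\]
For small $\zeta$, the gain of order $\zeta^{2/5}$ outweighs the loss of order
$\zeta$. Prescribing a singular profile through higher Hermite modes is an idea
from \cite{HV,AVe,AIK}; related constructions of flows with given tangent flows
appear in \cite{St,CLSZ}. Here we excite two modes, of degrees $10$ and $4$, in
different unstable directions of the cross section. Their degrees are matched to
the exponent $2/5$, so that $z$ neither decays nor becomes large.

\medskip
\noindent\textbf{The limits.} In Section~\ref{sec:limits}, we estimate the
curvature of this flow and identify its blow-ups.

\subsection{A criterion for non-solitons}

The following observation will let us recognize that a limit is not a soliton.

\begin{lemma}\label{lem:nonsoliton}
Let $(N,h)$ be a closed manifold of constant scalar curvature that is not
Einstein. Then the product $g$ of $h$ with the Euclidean metric on $\R^k$ does not
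satisfy $\Rc+\frac12\cL_Zg=\kappa g$ for any vector field $Z$ and constant
$\kappa$.
\end{lemma}

\begin{proof}
The slice $\{0\}\times N$ is totally geodesic. On it, the equation restricts to
$\Rc(h)+\frac12\cL_{Z'}h=\kappa h$, where $Z'$ is the tangential part of $Z$. The
trace-free Ricci tensor $E$ of $h$ is divergence free, because the scalar
curvature is constant. Pairing the equation with $E$ and integrating gives
$\int_N|E|^2=0$, a contradiction.
\end{proof}

\section{The homogeneous flow on $\CP^3$}\label{sec:fiber}

\subsection{Invariant metrics and their curvature}

Regard $\CP^3$ as the twistor space of the unit sphere $S^4$. Let $g_H$ be the
lift of the metric of $S^4$ to the horizontal distribution $H$, and let $g_V$ be
the unit round metric on the fibers $S^2$. The $\mathrm{Sp}(2)$-invariant metrics
are
\[
h=A\,g_H+B\,g_V,\qquad A,B>0 .
\]
We put $y=B/A$.

Take $A=1$ for the moment. Let $e_i$ and $v_a$ be orthonormal horizontal and
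vertical frames. Let $\omega^1,\omega^2,\omega^3$ be an orthogonal basis of
self-dual forms on $H$, each of length $\sqrt2$, where $\omega^3$ represents the
given point of the twistor space. The fibers are totally geodesic, and for a
suitable choice of $v_1,v_2$, the O'Neill tensor is
$\frac12\sqrt y\,(\omega^1v_1+\omega^2v_2)$. O'Neill's formulas \cite[Ch.~9]{Be}
then give, with $\epsilon$ a suitably oriented area form of the fiber,
\begin{align*}
R_{ijkl}&=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}
 -\frac y4\sum_{a=1}^2\bigl(2\omega^a_{ij}\omega^a_{kl}
 +\omega^a_{ik}\omega^a_{jl}-\omega^a_{il}\omega^a_{jk}\bigr),\\
R_{iajb}&=\frac y4\,\delta_{ij}\delta_{ab}+\frac{2-y}4\,\omega^3_{ij}\epsilon_{ab},
\qquad R_{ijab}=\frac{2-y}2\,\omega^3_{ij}\epsilon_{ab}.
\end{align*}
The fibers have curvature $1/y$, and all components with an odd number of
vertical indices vanish.

So the curvature operator equals $1-y$ on the span of $\omega^1,\omega^2$ and
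$1-y/2$ on $\Lambda^2_-H$. On the mixed two-forms, it has eigenvalues $1/2$ and
$(y-1)/2$, each of multiplicity four. On the span of $\omega^3/\sqrt2$ and
$v_1\wedge v_2$, it has the matrix
\begin{equation}\label{eq:block}
\begin{pmatrix}1+y/2&\sqrt2\,(1-y/2)\\ \sqrt2\,(1-y/2)&1/y\end{pmatrix}.
\end{equation}
(At $y=1$, one recovers the Fubini--Study eigenvalues $2$, $\frac12$, $0$, with
multiplicities $1$, $8$, $6$.) Adding squares and restoring $A$, we obtain
\begin{equation}\label{eq:norm}
|\Rm(h)|^2=\sum R_{\mu\nu\kappa\lambda}^2=\frac{4S(y)}{A^2},\qquad
S(y)=12-12y+5y^2+y^{-2}.
\end{equation}
The horizontal and vertical Ricci eigenvalues are
\[
r_H=\frac{3-y}A,\qquad r_V=\frac{y+y^{-1}}A .
\]
Hence $h$ is Einstein exactly when $y=1$ or $y=\frac12$. The second case is
$h_{\mathrm{NK}}$.

\subsection{First integrals}

Put $\xi=2y-1$. The Ricci flow of $h$ is the system
\[
\dot A=-5+\xi,\qquad \dot\xi=\frac{2\xi(1-\xi)}A .
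\]
Ancient solutions of such systems were studied in \cite{BKN}. This one can be
integrated explicitly. Define
\begin{equation}\label{eq:sp}
q=\frac A{5(1-\xi)^2},\qquad s=\Bigl(1-\frac53\xi\Bigr)q,\qquad p=\xi\,q^{2/5}.
\end{equation}
Then $\dot q=-1/(1-\xi)$, and differentiation gives
\begin{equation}\label{eq:trivial}
\dot s=-1,\qquad\dot p=0 .
\end{equation}
The scale-invariant quantity
\[
z=ps^{-2/5}=\xi\Bigl(1-\frac53\xi\Bigr)^{-2/5}
\]
is a smooth coordinate near $\xi=0$. Fix $z_0>0$ so that $\xi$ is a smooth
function of $z\in[-z_0,z_0]$, with $|\xi|\leq\frac12$. Then $(s,p)$ are coordinates
on the set of metrics with $|z|\leq z_0$. Writing
$U=(\alpha,\beta)=(\log A,\log B)$, we have
\begin{equation}\label{eq:Psi}
U=(\log s)(1,1)+\Psi(z)
\end{equation}
for a smooth function $\Psi$. In this range, $h$ is Einstein if and only if $z=0$.

\subsection{The curvature along the unstable direction}

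\begin{lemma}\label{lem:F}
One has $|\Rm(h)|=F(z)/s$, where $F$ is smooth and positive on $[-z_0,z_0]$, and
\[
F(0)=\frac3{\sqrt5},\qquad\frac{F'(0)}{F(0)}=-\frac8{45}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:norm} and \eqref{eq:sp},
\[
s|\Rm(h)|=\frac{2(3-5\xi)}{15(1-\xi)^2}\sqrt{S\Bigl(\frac{1+\xi}2\Bigr)} .
\]
We have $S(\frac12)=\frac{45}4$ and $S'(\frac12)=-23$, and $dz/d\xi=1$ at $\xi=0$.
So $F(0)=3/\sqrt5$, and the logarithmic derivative at $0$ is
$-\frac53+2-\frac{23}{45}=-\frac8{45}$.
\end{proof}

\section{Construction of the neckpinch}\label{sec:neck}

\subsection{The evolution equations}

On $S^1\times\CP^3$, with $S^1=\R/2\pi\mathbb Z$, consider metrics
\[
g=\varphi^2dx^2+e^{\alpha}g_H+e^{\beta}g_V ,
\]
where $U=(\alpha,\beta)$ is even in $x$ and $\varphi$ depends only on time. Let
$\pd_\ell=\varphi^{-1}\pd_x$. The shape operator $L$ of a fiber has eigenvalues
$\alpha_\ell/2$ and $\beta_\ell/2$, with multiplicities $4$ and $2$. Thus
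$\tr L=w_\ell$, where $w=2\alpha+\beta$.

The mixed components of $\Rc$ vanish, since $\CP^3$ has no nonzero invariant
one-form. Along the fibers, $\Rc$ is the endomorphism
$\Rc(h)-L_\ell-w_\ell L$, and
\begin{equation}\label{eq:Rcll}
\Rc(\pd_\ell,\pd_\ell)=-w_{\ell\ell}-\alpha_\ell^2-\tfrac12\beta_\ell^2 .
\end{equation}
Adding $\nabla^2w$ removes both terms that contain $w$, as in \cite{L}. We
therefore study the modified flow
\begin{equation}\label{eq:modified}
\pd_tg=-2\Rc-2\nabla^2w-\cL_{\varphi^{-2}J\pd_x}\,g .
\end{equation}
The function $J$ is chosen to keep $\varphi$ independent of $x$. (A nonlocal drift
of this kind arises whenever arclength is used as a coordinate; compare
\cite{AK}.) Introduce a new time $\theta$ by $dt=\varphi^2d\theta$, and set
\[
e=\alpha_x^2+\tfrac12\beta_x^2,\qquad
\bar e=\frac1{2\pi}\int_{S^1}e\,dx,\qquad
J=\int_0^x(e-\bar e)\,dx .
\]
Then \eqref{eq:modified} is equivalent to
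\begin{equation}\label{eq:U}
U_\theta=U_{xx}-JU_x+\varphi^2V(U),\qquad
(\log\varphi)_\theta=\bar e,\qquad t_\theta=\varphi^2 .
\end{equation}
Here $V=-2(r_H,r_V)$ is the vector field of the homogeneous flow. We normalize so
that $\varphi\to1$ and $t\to0$ as $\theta\nearrow0$.

A smooth solution of \eqref{eq:U} becomes a Ricci flow after it is pulled back by
diffeomorphisms of $S^1$. These fix $x=0$, because they are generated by odd
vector fields.

\subsection{Equations for $T$ and $P$}

Define
\[
T=s(U)+t,\qquad P=p(U).
\]
By \eqref{eq:trivial}, both quantities would be constant in time if the fibers
evolved independently. We also write
\[
s=T-t,\qquad z=Ps^{-2/5},\qquad X=\frac{T_x}s,\qquad Y=\frac{P_x}{s^{2/5}} .
\]

\begin{lemma}\label{lem:TP}
There are quadratic forms $\cQ_0,\cQ_1,\cQ_2$ in $(X,Y)$, whose coefficients are
smooth functions of $z\in[-z_0,z_0]$, with the following property. Where $s>0$ and
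$|z|\leq z_0$, one has $e=\cQ_0$, and the first equation in \eqref{eq:U} is
equivalent to
\begin{equation}\label{eq:TP}
T_\theta-T_{xx}=-JT_x-s\,\cQ_1,\qquad
P_\theta-P_{xx}=-JP_x-s^{2/5}\cQ_2 .
\end{equation}
\end{lemma}

\begin{proof}
For any function $\Phi(U)$, the first equation in \eqref{eq:U} gives
\[
\Phi_\theta-\Phi_{xx}=-J\Phi_x-D^2\Phi(U_x,U_x)+\varphi^2D\Phi(V).
\]
By \eqref{eq:trivial}, the last term is $-t_\theta$ for $\Phi=s$ and $0$ for
$\Phi=p$. Replacing $U$ by $U+(c,c)$ multiplies $s$ by $\exp(c)$ and $p$ by
$\exp(2c/5)$. So $s^{-1}D^2s$ and $s^{-2/5}D^2p$ depend only on $z$. Finally,
\eqref{eq:Psi} shows that
\begin{equation}\label{eq:Ux}
U_x=X\,(1,1)+\Bigl(Y-\frac25zX\Bigr)\Psi'(z).
\end{equation}
The computation can be reversed, because $(s,p)$ are coordinates.
\end{proof}

We write
\[
\cQ_1=c_1(z)X^2+c_2(z)XY+c_3(z)Y^2 .
\]

\subsection{The linear equation}

Represent points of $S^1$ by $x\in[-\pi,\pi]$. For $-1\leq\theta<0$, put
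\[
\rho=(x^2+|\theta|)^{1/2}<4,\qquad \Lambda=\rho^2/|\theta|\geq1 .
\]
We will solve the heat equation so that the solution vanishes to high order at
$(x,\theta)=(0,0)$. To do so, we remove finitely many modes from the Duhamel
solution. This is a classical device (see \cite{AV}, for example). We include a
proof because our sources are unbounded as $\theta\nearrow0$.

\begin{lemma}\label{lem:linear}
Let $0\leq a<\frac12$, and let $\gamma>2$ be a non-integer. There is a linear
operator $\cG_\gamma$ with the following properties. If $f$ is even in $x$,
measurable, and $|f|\leq\rho^{\gamma-2}\Lambda^a$ on $S^1\times[-1,0)$, then
$u=\cG_\gamma f$ is even, solves $u_\theta-u_{xx}=f$, and satisfies
\[
|u|+\rho|u_x|\leq C(\gamma,a)\,\rho^\gamma .
\]
On compact subsets of $S^1\times[-1,0)$, the functions $u$ and $u_x$ are
equicontinuous for all such $f$. They converge locally uniformly whenever such $f$
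converge pointwise.
\end{lemma}

\begin{proof}
Let $r_j=2^{2-j}$, $j\geq0$. Let $f_j$ be the restriction of $f$ to
$\{r_j/2<\rho\leq r_j\}$, extended by zero. Let $w_j$ be the Duhamel solution with
source $f_j$ that vanishes for $\theta\leq-1$.

The heat kernel of $S^1$ at time $\lambda$ has $L^1$ norm $1$, and its derivative
has $L^1$ norm at most $C\lambda^{-1/2}$. The source $f_j$ is supported in
$|\theta|\leq r_j^2$ and is bounded by $r_j^{\gamma-2+2a}|\theta|^{-a}$. Since
$|\theta'|\geq\theta-\theta'$ for $\theta'<\theta<0$, we get
\[
|w_j|+r_j|\pd_xw_j|\leq Cr_j^{\gamma-2+2a}\int_0^{r_j^2}
\bigl(1+r_j\lambda^{-1/2}\bigr)\lambda^{-a}\,d\lambda\leq Cr_j^\gamma .
\]
The function $w_j$ is caloric where $\rho<r_j/2$. So on $\{\rho\leq r_j/4\}$, it
is smooth up to $\theta=0$, with
$|\pd_x^k\pd_\theta^lw_j|\leq C_{k,l}\,r_j^{\gamma-k-2l}$.

Choose the integer $N$ with $2N<\gamma<2N+2$. By Vandermonde's determinant, the
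span of the functions $\exp(-k^2\theta)\cos kx$, $0\leq k\leq N$, has a basis
$H_0,\dots,H_N$ with $\pd_x^{2k}H_i(0,0)=\delta_{ik}$ for $k\leq N$. These are
periodic versions of the even Hermite modes. The Taylor series of a caloric
function is determined by its $x$-derivatives, so
$|H_i|+\rho|\pd_xH_i|\leq C\rho^{2i}$. Put
\[
u_j=w_j-\sum_{i=0}^Nb_{ij}H_i,\qquad
b_{ij}=\pd_x^{2i}w_j(0,0)=O(r_j^{\gamma-2i}).
\]
Where $\rho\geq r_j/4$, the bounds above give
\[
|u_j|+\rho|\pd_xu_j|\leq C\rho\,r_j^{\gamma-1}
+C\sum_{i=0}^Nr_j^{\gamma-2i}\rho^{2i}.
\]
Where $\rho\leq r_j/4$, the function $u_j$ is even and caloric, and its
derivatives at the origin of parabolic order less than $2N+2$ vanish. Taylor's
theorem gives
\[
|u_j|+\rho|\pd_xu_j|\leq Cr_j^{\gamma-2N-2}\rho^{2N+2}.
\]
Both bounds sum geometrically over the relevant $j$ to $C\rho^\gamma$. We define
$\cG_\gamma f=\sum_ju_j$.

On a compact set of negative times, $f$ is uniformly bounded, and $\cG_\gamma f$
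differs from the Duhamel solution by a bounded combination of the $H_i$. This
gives equicontinuity. Each of $w_j$, $\pd_xw_j$, and $b_{ij}$ is an integral to
which dominated convergence applies, and the series converge uniformly in $f$.
This proves the last assertion.
\end{proof}

\subsection{The leading terms and a corrector}

Let $\sigma(x)=2\sin(x/2)$, so that $\sigma^2=2-2\cos x$ and
$\frac2\pi|x|\leq|\sigma|\leq|x|$. The heat semigroup $\exp(\theta\pd_x^2)$ acts on
trigonometric polynomials for either sign of $\theta$. For $0<\delta\leq1$, define
\[
T_0=\exp(\theta\pd_x^2)\,\sigma^{10},\qquad
P_0=-\delta\exp(\theta\pd_x^2)\,\sigma^4 .
\]
These functions are caloric, and they vanish at the origin to parabolic orders
$10$ and $4$. Hence
\begin{equation}\label{eq:leading}
\begin{aligned}
|T_0|+\rho|\pd_xT_0|&\leq C\rho^{10},&\qquad
|T_0-\sigma^{10}|&\leq C|\theta|\rho^8,\\
|P_0|+\rho|\pd_xP_0|&\leq C\delta\rho^4,&
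|P_0+\delta\sigma^4|&\leq C\delta|\theta|\rho^2 .
\end{aligned}
\end{equation}

One term in \eqref{eq:TP} is too large to be treated as an error, namely
$c_3(0)sY^2\approx c_3(0)|t|^{1/5}(\pd_xP_0)^2$. But this is a trigonometric
polynomial in $x$, so it can be integrated backward from $\theta=0$. Given a
continuous function $t(\theta)$ with $|t-\theta|\leq|\theta|/2$, put
\[
W(\cdot,\theta)=-\int_\theta^0|t(\theta')|^{1/5}
\exp\bigl((\theta-\theta')\pd_x^2\bigr)
\bigl[(\pd_xP_0)^2(\cdot,\theta')\bigr]\,d\theta' .
\]

\begin{lemma}\label{lem:W}
One has $W_\theta-W_{xx}=|t|^{1/5}(\pd_xP_0)^2$ and
$|W|+\rho|W_x|\leq C|\theta|^{6/5}\rho^6$.
\end{lemma}

\begin{proof}
The equation follows by differentiation. The function
$\exp(\lambda\pd_x^2)[(\pd_xP_0)^2(\cdot,\theta')]$ is smooth in
$(x,\theta',\lambda)$. It vanishes to order $6$ at the origin if $\theta'$ and
$\lambda$ are given weight $2$, because $\pd_\lambda$ acts on it as $\pd_x^2$. In
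the integral, $|\theta'|$ and $|\lambda|$ are at most $|\theta|$. So this function
is $O(\rho^6)$ there, and its $x$-derivative is $O(\rho^5)$.
\end{proof}

\subsection{Pointwise estimates}

Fix
\[
\gamma_1=10+\tfrac1{10},\qquad\gamma_2=5+\tfrac34 .
\]
For $0<\tau\leq1$, let $\cK$ be the set of triples $(u,v,t)$ of the following
kind. The functions $u,v$ are even in $x$, and $u,v,u_x,v_x$ are continuous on
$S^1\times[-\tau,0)$. The function $t$ is continuous on $[-\tau,0)$. They satisfy
\begin{equation}\label{eq:K}
|u|+\rho|u_x|\leq\delta\rho^{\gamma_1},\qquad
|v|+\rho|v_x|\leq\delta\rho^{\gamma_2},\qquad
|t-\theta|\leq\tfrac12|\theta| .
\end{equation}
To each triple we associate
\begin{equation}\label{eq:ansatz}
T=T_0-c_3(0)W+u,\qquad P=P_0+v .
\end{equation}
These determine $s,z,X,Y$, and then $e=\cQ_0$, $\bar e$, and $J$, by the formulas
above. For the rest of this section, constants $C$ are independent of $\delta$,
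$\tau$, and the triple. We abbreviate
\[
\mu=\rho^{10}/s .
\]

\begin{lemma}\label{lem:pointwise}
If $\delta$ and $\tau$ are small enough, then $\delta\leq z_0$, and every triple
in $\cK$ satisfies $|z|\leq z_0$ and
\begin{gather}
C^{-1}(\rho^{10}+|\theta|)\leq s\leq C(\rho^{10}+|\theta|),\label{eq:s}\\
|T|+\rho|T_x|\leq C(\rho^{10}+|\theta|^{6/5}\rho^6),\qquad
|P|+\rho|P_x|\leq C\delta\rho^4,\label{eq:TPbounds}\\
|X|+|Y|\leq C\rho^3s^{-2/5}.\label{eq:XY}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:TPbounds} follow from \eqref{eq:leading}, \eqref{eq:K}, and
Lemma~\ref{lem:W}. The same estimates give
\[
|T-\sigma^{10}|\leq C\bigl(|\theta|\rho^8+|\theta|^{6/5}\rho^6+\delta\rho^{10}\bigr)
\leq C(\tau^{1/5}+\delta)(\rho^{10}+|\theta|).
\]
Here we used $|\theta|^{1/5}\rho^8\leq\rho^{10}+|\theta|$. Since $\sigma^{10}+|t|$
is comparable to $\rho^{10}+|\theta|$, we obtain \eqref{eq:s}. In particular
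$\mu\leq C$, so that $|z|\leq C\delta\mu^{2/5}\leq z_0$ for small $\delta$.

Finally, $\rho|Y|\leq C\mu^{2/5}$, and
\[
\rho|X|\leq C(\mu+s^{1/5}\rho^6)=C(\mu+s^{4/5}\mu^{3/5})\leq C\mu^{2/5}.
\]
This is \eqref{eq:XY}.
\end{proof}

We now fix $\delta$ as in the lemma. We will decrease $\tau$ once more.

\subsection{An estimate for the drift}

\begin{lemma}\label{lem:J}
Every triple in $\cK$ satisfies
\[
\bar e+|J|\leq C|\theta|^{-1/10}\qquad\text{and}\qquad
\rho|J|\leq C\rho^{9/5}\Lambda^{3/10}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:XY}, $0\leq e\leq C\rho^6s^{-4/5}$. Hence
\[
\int_{S^1}e\,dx\leq C\int_0^\pi\frac{x^6+|\theta|^3}{(x^{10}+|\theta|)^{4/5}}\,dx
\leq C|\theta|^{-1/10},
\]
which gives the first estimate. We also have
$\int_0^{|x|}e\,dx\leq C\rho^7|\theta|^{-4/5}$. The geometric mean of this bound
and the previous one, with weights $\frac27$ and $\frac57$, is
$C\rho^2|\theta|^{-3/10}$. Therefore
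\[
\rho|J|\leq C\bigl(\rho^3|\theta|^{-3/10}+\rho^2|\theta|^{-1/10}\bigr)
=C\bigl(\rho^{12/5}\Lambda^{3/10}+\rho^{9/5}\Lambda^{1/10}\bigr).
\]
Now use $\rho<4$ and $\Lambda\geq1$.
\end{proof}

\subsection{Estimates for the nonlinear terms}

By Lemma~\ref{lem:W}, the functions \eqref{eq:ansatz} solve \eqref{eq:TP} exactly
when $u_\theta-u_{xx}=f_1$ and $v_\theta-v_{xx}=f_2$, where
\[
f_1=-JT_x-s\,\cQ_1+c_3(0)|t|^{1/5}(\pd_xP_0)^2,\qquad
f_2=-JP_x-s^{2/5}\cQ_2 .
\]
Both functions are even in $x$.

\begin{lemma}\label{lem:nonlinear}
Every triple in $\cK$ satisfies
\[
|f_k|\leq C\tau^{1/40}\rho^{\gamma_k-2}\Lambda^{17/40},\qquad k=1,2 .
\]
\end{lemma}

\begin{proof}
Since $\rho^{1/20}=|\theta|^{1/40}\Lambda^{1/40}$, it suffices to show that
\begin{equation}\label{eq:goal}
|f_1|\leq C\rho^{8+3/20}\Lambda^{2/5},\qquad|f_2|\leq C\rho^{19/5}\Lambda^{2/5}.
\end{equation}
We use $|\theta|\leq\rho^2$ and $|\theta|\leq Cs$ freely. By \eqref{eq:s},
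\begin{equation}\label{eq:mu}
\mu\leq C\qquad\text{and}\qquad\mu\leq C\rho^{10}/|\theta|=C\rho^8\Lambda .
\end{equation}

For $f_2$, Lemmas~\ref{lem:pointwise} and \ref{lem:J} give
\[
|JP_x|\leq C\rho^{19/5}\Lambda^{3/10},\qquad
s^{2/5}|\cQ_2|\leq C\rho^2\mu^{2/5}\leq C\rho^{26/5}\Lambda^{2/5}.
\]
This proves the second estimate in \eqref{eq:goal}.

For $f_1$, note that $\rho|T_x|\leq C\rho^{42/5}$ by \eqref{eq:TPbounds}. So
\[
|JT_x|\leq C\rho^{8+1/5}\Lambda^{3/10}.
\]
The remaining part of $f_1$ is, up to sign,
\begin{multline*}
c_1\frac{T_x^2}s+c_2\frac{T_xP_x}{s^{2/5}}+\bigl(c_3(z)-c_3(0)\bigr)s^{1/5}P_x^2\\
+c_3(0)\bigl(s^{1/5}-|t|^{1/5}\bigr)P_x^2
+c_3(0)|t|^{1/5}\bigl(P_x^2-(\pd_xP_0)^2\bigr).
\end{multline*}
We estimate these terms in order. Because $s-|t|=T$, we have
$|s^{1/5}-|t|^{1/5}|\leq|T|s^{-4/5}$. So \eqref{eq:TPbounds} gives
\begin{align*}
T_x^2/s&\leq C\rho^8\mu+C\rho^{10}|\theta|^{7/5},\\
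|T_xP_x|s^{-2/5}&\leq C\rho^8\mu^{2/5}+C\rho^8|\theta|^{4/5},\\
|z|s^{1/5}P_x^2&\leq C\rho^8\mu^{1/5},\\
\bigl|s^{1/5}-|t|^{1/5}\bigr|P_x^2&\leq C\rho^8\mu^{4/5}+C\rho^{12}|\theta|^{2/5}.
\end{align*}
By \eqref{eq:mu}, each of these is at most
$C\rho^8(\mu^{1/5}+\rho^{8/5})\leq C\rho^{8+8/5}\Lambda^{1/5}$. The last term is
bounded by
\[
C|t|^{1/5}|v_x|\,|2\pd_xP_0+v_x|\leq C\rho^{2/5}\rho^{19/4}\rho^3=C\rho^{8+3/20}.
\]
This proves the first estimate in \eqref{eq:goal}.
\end{proof}

\subsection{Existence of the solution}

\begin{proposition}\label{prop:existence}
If $\tau$ is small enough, there is a triple in $\cK$ for which \eqref{eq:ansatz}
defines a smooth solution of \eqref{eq:U} on $S^1\times(-\tau,0)$. It satisfies
$\varphi=1+O(|\theta|^{9/10})$ and $t=\theta+O(|\theta|^{19/10})$.
\end{proposition}

\begin{proof}
Give $\cK$ the topology of locally uniform convergence of $u,u_x,v,v_x,t$ for
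$-\tau\leq\theta<0$. It is then a nonempty closed convex subset of a Fr\'echet
space. Given a triple, extend $f_1$ and $f_2$ by zero to $\theta<-\tau$, and define
\[
\tilde u=\cG_{\gamma_1}f_1,\qquad\tilde v=\cG_{\gamma_2}f_2,\qquad
\tilde t(\theta)=-\int_\theta^0\varphi^2\,d\theta',
\]
where
\[
\varphi(\theta)=\exp\Bigl(-\int_\theta^0\bar e\,d\theta'\Bigr).
\]
Apply Lemma~\ref{lem:linear} with $a=\frac{17}{40}$. By Lemma~\ref{lem:nonlinear},
$\tilde u$ and $\tilde v$ obey the bounds in \eqref{eq:K} with $C\tau^{1/40}$ in
place of $\delta$. By Lemma~\ref{lem:J}, $|\log\varphi|\leq C|\theta|^{9/10}$, and
so $|\tilde t-\theta|\leq C|\theta|^{19/10}$. Hence
$(u,v,t)\mapsto(\tilde u,\tilde v,\tilde t)$ maps $\cK$ into itself when $\tau$ is
small.

The image is precompact, by Lemma~\ref{lem:linear} and because $\tilde t$ is
uniformly Lipschitz. If a sequence of triples converges, then $W$ and $W_x$
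converge by dominated convergence. So $e$, $J$, $f_1$, and $f_2$ converge
pointwise. Lemma~\ref{lem:linear} and the integrable bound for $\bar e$ then show
that the map is continuous. The Schauder--Tychonoff theorem provides a fixed point.

At the fixed point, $T$ and $P$ solve \eqref{eq:TP} with locally bounded
right-hand sides. By the $L^p$ estimates, $T_x$ and $P_x$ are locally H\"older
continuous. The coefficients $J$, $\varphi$, and $t$ are at least as regular as
$e$, so repeated use of the Schauder estimates shows that the solution is smooth.
By Lemma~\ref{lem:TP}, it solves \eqref{eq:U}.
\end{proof}

\section{Asymptotics of the solution}\label{sec:limits}

From now on, we consider the solution of Proposition~\ref{prop:existence} for
$-\tau/2\leq\theta<0$, together with its Ricci flow. Constants may depend on this
solution. Note that $s$ is comparable to $|x|^{10}+|t|$, and that the distance to
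$\Sigma=\{x=0\}$ is $d=\varphi|x|$.

\subsection{Derivative estimates}

\begin{lemma}\label{lem:derivatives}
One has
\[
s^{1/2}|U_\ell|\leq Cs^{1/10},\qquad s|U_{\ell\ell}|\leq Cs^{1/20},\qquad
s^{k/2}|\pd_\ell^kU|\leq C_k\quad(k\geq1).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:Ux} and \eqref{eq:XY}.

For the others, fix $(x_1,\theta_1)$, and let $s_1$ and $t_1$ be the values of $s$
and $t$ there. Let $x(\theta)$ solve $dx/d\theta=J$ with $x(\theta_1)=x_1$. In the
variables $t$ and $\ell=\varphi\cdot(x-x(\theta))$, equation \eqref{eq:U} becomes
\begin{equation}\label{eq:local}
U_t=U_{\ell\ell}
-\Bigl(\int_0^\ell\bigl(\alpha_\ell^2+\tfrac12\beta_\ell^2\bigr)d\ell\Bigr)U_\ell+V(U).
\end{equation}
Let $r=c\sqrt{s_1}$, with $c$ small, and consider the cylinder $|\ell|\leq r$,
$t_1-r^2\leq t\leq t_1$. By Lemma~\ref{lem:J},
$|x(\theta)-x_1|\leq Cr^{9/5}$ there. So $|x-x_1|\leq Cr$ on the cylinder. Since
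$r^{10}\leq Cc^{10}s_1$, it follows that $s$ is comparable to $s_1$ there.

Rescale the cylinder to unit size, and subtract $(\log s_1)(1,1)$ from $U$. The
resulting function $\hat U$ is bounded, and its first space derivative is at most
$Cs_1^{1/10}$. It satisfies \eqref{eq:local} with $V(U)$ replaced by
$c^2V(\hat U)$. Interior $L^p$ and Schauder estimates bound all derivatives of
$\hat U$ on the cylinder of half the size. Interpolating between the first and
third space derivatives bounds the second by $Cs_1^{1/20}$.
\end{proof}

\subsection{The curvature profile}

By the Gauss, Codazzi, and Riccati equations, the curvature tensor of $g$ differs
from that of $d\ell^2+h$, with the fiber metric $h$ held constant, by at most
\[
C\bigl(|U_{\ell\ell}|+|U_\ell|^2+s^{-1/2}|U_\ell|\bigr).
\]
The last term accounts for the covariant derivative of $L$ along the fiber. Thus
Lemmas~\ref{lem:F} and \ref{lem:derivatives} give
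\begin{equation}\label{eq:curv}
s|\Rm|=F(z)+O(s^{1/20}).
\end{equation}
In particular $|\Rm|\leq C/s\leq C/|t|$.

Put
\[
\zeta=\frac{d^{10}}{d^{10}+|t|},\qquad
G(\zeta)=(1-\zeta)F(-\delta\zeta^{2/5}).
\]

\begin{lemma}\label{lem:profile}
As $s\to0$, one has
\begin{equation}\label{eq:sz}
s=(1+o(1))(d^{10}+|t|),\qquad z=-\delta\zeta^{2/5}+o(1).
\end{equation}
Moreover, \eqref{eq:profile} holds, and $\max_{[0,1]}G>G(0)=3/\sqrt5$.
\end{lemma}

\begin{proof}
If $s\to0$, then $\rho\to0$. By \eqref{eq:leading}, \eqref{eq:K}, and
Lemma~\ref{lem:W},
\begin{align*}
T-x^{10}&=O\bigl(x^{12}+|\theta|\rho^8+|\theta|^{6/5}\rho^6+\rho^{\gamma_1}\bigr)=o(s),\\
P+\delta x^4&=O\bigl(x^6+|\theta|\rho^2+\rho^{\gamma_2}\bigr)=o(s^{2/5}).
\end{align*}
Since $\varphi\to1$, this proves \eqref{eq:sz}.

Together with \eqref{eq:curv}, these relations show that $|t|\,|\Rm|-G(\zeta)$ is
uniformly small where $s$ is small. Where $s$ is bounded from below, both
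$|t|\,|\Rm|$ and $G(\zeta)$ are $O(|t|)$. This proves \eqref{eq:profile}.

Finally, Lemma~\ref{lem:F} gives
\[
G(\zeta)=\frac3{\sqrt5}\Bigl(1+\frac{8\delta}{45}\,\zeta^{2/5}+O(\zeta^{4/5})\Bigr)
\qquad\text{as }\zeta\searrow0 .
\]
So $G(\zeta)>G(0)$ for small positive $\zeta$.
\end{proof}

\subsection{The singular set}

By \eqref{eq:Rcll} and Lemma~\ref{lem:derivatives},
$|\Rc(\pd_\ell,\pd_\ell)|\leq C|t|^{-19/20}$, which is integrable in time. So
under the Ricci flow, the distance from any given fiber to $\Sigma$ changes by at
most a bounded factor. Every point outside $\Sigma$ thus has a neighborhood on
which $s$ stays bounded from below, and on which the curvature stays bounded.

On $\Sigma$, we have $|t|\,|\Rm|\to3/\sqrt5$. Hence the flow has a Type I
singularity at $t=0$, exactly on $\Sigma$.

\subsection{The blow-up limits}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to identify the limits. If $D=\infty$, then $\zeta\to1$, and the
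assertion follows from \eqref{eq:profile}.

Suppose that $D<\infty$. By \eqref{eq:sz}, at the points $(p_i,t_i)$ we have
\[
s/|t_i|\to D+1,\qquad z\to-\delta\Bigl(\frac D{D+1}\Bigr)^{2/5}.
\]
Let $h_D(t)$, $t<0$, be the invariant metric on $\CP^3$ with coordinates
\[
s=D-t,\qquad p=-\delta D^{2/5}.
\]
It has $|z|\leq\delta\leq z_0$ at all times, and by \eqref{eq:trivial} it solves
Ricci flow. By Lemma~\ref{lem:derivatives}, the metrics $|t_i|^{-1}g(t_i)$, based
at $p_i$, converge smoothly to $\R\times(\CP^3,h_D(-1))$.

The rescaled flows satisfy $|\Rm|\leq C/|t|$. So by \cite{H2}, every subsequence
has a further subsequence converging to a complete flow on $(-\infty,0)$ with the
same bound. Complete Ricci flows of bounded curvature that agree at one time agree
at all later times \cite{CZ} and at all earlier times \cite{K}. Hence the limit is
$\R\times(\CP^3,h_D(t))$.

If $D=0$, then $z\equiv0$, and this is the shrinking soliton over
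$h_{\mathrm{NK}}$. If $D>0$, then $z\neq0$ at every time. So $h_D(t)$ is
homogeneous and not Einstein, and Lemma~\ref{lem:nonsoliton} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Multiply the flow of Theorem~\ref{thm:main} by a flat torus of dimension $n-7$.
This does not change $|\Rm|$. By \eqref{eq:profile},
$|t|\max_M|\Rm|\to\Omega=\max G$. Choose $c<1$ with $c\,\Omega>G(0)$.

Let $(p_i,t_i)$ be as in the statement, and pass to a subsequence along which
$\zeta$ converges. Its limit $\zeta_\infty$ satisfies
$G(\zeta_\infty)\geq c\,\Omega>G(0)>G(1)$. So $0<\zeta_\infty<1$, that is,
$0<D<\infty$. Rescaling by the curvature differs from rescaling by $|t_i|^{-1}$
by a convergent positive factor. Hence, up to a dilation and a translation in
time, the limit is $\R^{n-6}\times(\CP^3,h_D(t))$. By Lemma~\ref{lem:nonsoliton},
it is not a soliton.

Any sequence that defines a Hamilton model satisfies the hypothesis for all large
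$i$, which proves the last assertion.
\end{proof}

\medskip
\textsc{Remark.} The same flow works if $|\Rm|$ denotes the operator norm of the
curvature operator. Near $y=\frac12$, this norm is $A^{-1}$ times the larger
eigenvalue of \eqref{eq:block}. That eigenvalue equals $\frac{11}4$ at
$y=\frac12$, with derivative $-\frac{19}6$. So in Lemma~\ref{lem:F}, one gets
$F'(0)/F(0)=-\frac8{33}$, which is again negative. By contrast, the first variation
of $s$ times the scalar curvature vanishes at $z=0$, and we make no claim about
blow-ups at points of maximal scalar curvature.

\end{document}
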